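# Integral quantum cluster structures on partial flag varieties of all types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grabowski and Launois proved that quantum Grassmannians are quantum cluster algebras over $\mathbb Q(q^{1/2})$. We prove that the quantum multi-homogeneous coordinate ring of every partial flag variety, in every Lie type, is an upper quantum cluster algebra over $\mathbb Z[q^{\pm1/2}]$, with no frozen variable inverted. We determine exactly when the cluster variables generate this ring, both without localisation and after inverting any set of principal minors. At $q=1$ this proves and sharpens a conjecture of Geiss, Leclerc and Schröer.

## 1. Introduction

### 1.1. Setting

Let $\mathfrak g$ be a complex simple Lie algebra with Dynkin diagram $I$, numbered as in Bourbaki. We use the standard notation $\alpha_i,\varpi_i,P,Q,W,w_0$, and write $\lambda(i)=\langle\alpha_i^\vee,\lambda\rangle$ and $a_{ij}=\alpha_j(i)$. Short roots have squared length $2$. For $J\subseteq I$ put
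$$P_J=\sum_{j\in J}\mathbb Z\varpi_j,\qquad P_J^+=\sum_{j\in J}\mathbb N\varpi_j,\qquad Q_J^+=\sum_{j\in J}\mathbb N\alpha_j .$$

Let $\mathbb A=\mathbb Z[q^{\pm1/2}]$ and $\mathbb K=\mathbb Q(q^{1/2})$. We take $U_q(\mathfrak g)$ over $\mathbb K$, with coproduct $E_i\mapsto E_i\otimes1+K_i\otimes E_i$. Let $U^+$ be the $\mathbb A$-subalgebra generated by the divided powers of the $E_i$.

For dominant $\lambda$, let $V_\lambda$ be the simple module with lowest weight vector $v_{-\lambda}$ of weight $-\lambda$. Let $R_\lambda$ be the set of matrix coefficients $u\mapsto\xi(uv_{-\lambda})$, where $\xi\in V_\lambda^*$ and $\xi(U^+v_{-\lambda})\subseteq\mathbb A$. Then
$$R_J=\bigoplus_{\lambda\in P_J^+}R_\lambda$$
is the standard integral form of the quantum multi-homogeneous coordinate ring of the partial flag variety of type $J$. The *principal minor* $\Delta_j\in R_{\varpi_j}$ is the coefficient of the lowest weight vector. For $\mathfrak g=\mathfrak{sl}_n$ and $|J|=1$, the ring $R_J$ is the integral quantum Grassmannian.

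For a quantum seed $\Sigma$ in the sense of [BZ05], let $\mathcal T(\Sigma)$ be the $\mathbb A$-span of its Laurent monomials with nonnegative exponents at the frozen variables. The algebra $\mathcal A(\Sigma)$ is generated over $\mathbb A$ by all cluster variables, frozen ones included. The upper algebra is $\mathcal U(\Sigma)=\bigcap\mathcal T(\Sigma')$, where $\Sigma'$ runs over the mutation class of $\Sigma$. Frozen variables are not inverted.

### 1.2. Previous results

- Grabowski and Launois [GL] proved that quantum Grassmannians are graded quantum cluster algebras over $\mathbb K$. They asked for an integral version and for an extension to all partial flag varieties. Jensen, King and Su [JKS] gave a categorical treatment.
- Jensen and Su [JS] treated partial flag varieties of type $A$ over $\mathbb C[q^{\pm1/2}]$. This is the strongest quantum result on $R_J$ that I know of.
- At $q=1$, Geiss, Leclerc and Schröer [GLS08] constructed a cluster subalgebra of the coordinate ring in simply laced type; see also [De, DI]. They conjectured [GLS08, §10] that the two rings agree after inverting the $\Delta_j$ with $\varpi_j$ **not minuscule**. They proved this in types $A_n$ and $D_4$, and also treated quadrics.
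- Also at $q=1$, Kadhem [Ka] proved equality in all types after inverting **all** the $\Delta_j$. Francone [Fr] identified the coordinate ring of the **complete** flag variety with an upper cluster algebra.

Integral quantum cluster structures are known for unipotent cells [KKKO, GY], following [GLS13]. For quantum coordinate rings of groups, see [QY, OQY, Dey].

### 1.3. New results

**Theorem A.** *For every $\mathfrak g$ and every nonempty $J\subseteq I$, there is an explicit $P_J$-graded quantum seed $\widehat\Sigma_J$, with the $\Delta_j$ $(j\in J)$ among its frozen variables, such that*
$$R_J=\mathcal U(\widehat\Sigma_J)\quad\text{over }\mathbb Z[q^{\pm1/2}].$$
*Every cluster monomial is a power of $q^{1/2}$ times an element of the dual canonical basis of $R_J$.*

Write $\mathcal A_J=\mathcal A(\widehat\Sigma_J)$. Call a node $j$ of a connected Dynkin diagram **good** if $\varpi_j$ is minuscule, or $j$ is node $1$ of $B_n$, or $j$ is node $3$ of $C_3$. Call it **bad** otherwise.

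| Diagram | Good nodes |
|---|---|
| $A_n$ | all |
| $B_n$, $n\ge2$ | $1,\ n$ |
| $C_3$ | $1,\ 3$ |
| $C_n$, $n\ge4$ | $1$ |
| $D_n$, $n\ge4$ | $1,\ n-1,\ n$ |
| $E_6$ | $1,\ 6$ |
| $E_7$ | $7$ |
| $E_8,\ F_4,\ G_2$ | none |

**Theorem B.** *Let $J_0\subseteq J$. The inclusion*
$$\mathcal A_J[\Delta_j^{-1}:j\in J_0]\ \subseteq\ R_J[\Delta_j^{-1}:j\in J_0]$$
*is an equality if and only if every $j\in J\setminus J_0$ is a good node of its connected component in $I\setminus J_0$. If this condition fails, the inclusion remains non-surjective after base change to any nonzero commutative $\mathbb A$-algebra.*

**Corollary C.**

1. *We have $R_J=\mathcal A_J$ if and only if every node of $J$ is good in $I$. In that case the cluster variables, each rescaled by a power of $q^{1/2}$, lie in the $\mathbb Z[q^{\pm1}]$-form of $R_J$ and generate it.*
2. *The Geiss–Leclerc–Schröer conjecture holds. So does its quantum analogue over $\mathbb A$, in every Lie type.*

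Part 1 covers all partial flag varieties of type $A$, quadrics, spinor varieties, the Cayley plane and the Freudenthal variety. The theorem of [GL] is the case $\mathfrak g=\mathfrak{sl}_n$, $|J|=1$, with scalars extended to $\mathbb K$. The negative statements concern the seed $\widehat\Sigma_J$; they do not exclude unrelated cluster structures.

Our seed combines the minimal homogenisation of [GLS08, Fr] with a multigraded form of the rescaling in [GL]. Comparing valuations along frozen variables is also the strategy of [Fr, QY]. Here that comparison follows from the exchange property of reduced words (§3). The obstruction in Theorem B is an inequality on the totally positive part (§6). Leclerc's imaginary vectors [Le] suggested where to look for it.

## 2. Results used

### 2.1. The unipotent coordinate ring

Let $A=\bigoplus_\beta A_\beta$ be the graded $\mathbb A$-dual of $U^+$, and write $|a|=\beta$ for $a\in A_\beta$. The coproduct of $u\in U^+$ has the form $\sum u'K_{|u''|}\otimes u''$, and the product on $A$ is $(ab)(u)=\sum a(u')b(u'')$. Setting $q^{1/2}=1$ and extending scalars to $\mathbb R$ gives $\mathbb R[N]$, where $N$ is the unipotent group with Lie algebra $\mathfrak n=\langle e_i\rangle$.

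For $\gamma,\delta\in W\varpi_i$, let $v_\gamma,v_\delta$ be the standard extremal vectors in the simple module of highest weight $\varpi_i$. The minor $D_{\gamma,\delta}\in A$ sends $u$ to the coefficient of $v_\gamma$ in $uv_\delta$. Put $D_\delta=D_{\varpi_i,\delta}$; it is nonzero. We write $\doteq$ for equality up to a power of $q^{1/2}$.

For a reduced word $\mathbf i=(i_1,\dots,i_r)$ of $w\in W$, put
$$w_k=s_{i_1}\cdots s_{i_k},\qquad \gamma_k=w_k\varpi_{i_k},\qquad \beta_k=w_{k-1}\alpha_{i_k},$$
where $w_{k-1}$ means the identity if $k=1$. Let $k^+$ and $k^-$ be the next and previous positions of the letter $i_k$, with values $\infty$ and $0$ if there are none. Call $k$ mutable if $k^+<\infty$. For mutable $k$ set
$$b_{lk}=\begin{cases}1&l=k^-,\\-1&l=k^+,\\ a_{i_li_k}&l<k<l^+<k^+,\\-a_{i_li_k}&k<l<k^+<l^+,\\0&\text{otherwise.}\end{cases}\tag{1}$$

Conventions in the sources differ by $q\leftrightarrow q^{-1}$, opposite multiplication and rescaling. These affect the normalising powers of $q^{1/2}$ and the overall sign of (1), neither of which matters below.

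**(F1)** ([GY, Theorems A, B and §7]; [Ki] for the PBW basis.) There are dual root vectors $z_k\in A_{\beta_k}$ whose ordered monomials $z_1^{m_1}\cdots z_r^{m_r}$ form an $\mathbb A$-basis of a subalgebra $A(w)$, and $A(w_0)=A$. There is a $Q$-graded quantum seed $\Sigma(\mathbf i)$, with variables $X_k\doteq D_{\gamma_k}$ and exchange matrix (1), such that
$$A(w)=\mathcal A(\Sigma(\mathbf i))=\mathcal U(\Sigma(\mathbf i)).$$
Both $z_k$ and $X_k$ depend only on $i_1,\dots,i_k$. If $k\le l$ and $i_k=i_l=i$, then $D_{w_{k-1}\varpi_i,\,w_l\varpi_i}$ is a cluster variable up to a power of $q^{1/2}$.

**(F2)** ([FHOO], [LO], [Q24, §6.2].) The quantum seeds of $A$ given by different reduced words of $w_0$ are mutation equivalent, up to relabelling.

**(F3)** ([KKKO] in symmetric type; [Q20], [Mc] in general.) Cluster monomials of $A(w)$ lie in the dual canonical basis, up to powers of $q^{1/2}$. We use this only for the last sentences of Theorem A and Corollary C(1).

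**(F4)** ([Lu93, 14.4.11, 27.1.7, 27.3.2].) The canonical basis elements of $U^+$ that do not kill $v_{-\lambda}$ give an $\mathbb A$-basis of $U^+v_{-\lambda}$. The embedding $V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$ sends the canonical basis into the canonical basis of the tensor product, so it splits on integral forms. Dually, $R_\lambda R_\mu=R_{\lambda+\mu}$. This holds over $\mathbb Z[q^{\pm1}]$, and also for semisimple $\mathfrak g$.

### 2.2. Compatibility and positivity

**(F5)** ([CL, Theorems 6.2, 6.3, 7.4].) In a skew-symmetrisable cluster algebra:

- if the expansion of a cluster variable $x$ in a cluster containing $y$ has no negative power of $y$, then $x$ and $y$ lie in a common cluster;
- cluster variables that pairwise lie in common clusters all lie in one cluster;
- the seeds containing a given set of cluster variables form a connected subgraph of the exchange graph.

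Specialisation at $q^{1/2}=1$ identifies the quantum and classical exchange graphs [BZ05, Theorem 6.1]. By the third statement, it is therefore injective on cluster variables. Hence (F5) also holds for quantum cluster algebras.

**(F6)** ([Lu94], [BZ97].) Put $n_i(t)=\exp(te_i)$, and let $N_{\ge0}$ be the monoid generated by the $n_i(t)$ with $t\ge0$. For a reduced word $\mathbf i$ of $w_0$, the set
$$N_{>0}=\{n_{i_1}(t_1)\cdots n_{i_r}(t_r):t_k>0\}$$
is independent of $\mathbf i$, dense in $N_{\ge0}$, and Zariski dense in $N$. The classical minors $D_{\gamma_k}$ define a bijection $N_{>0}\to\mathbb R_{>0}^r$.

## 3. Degree functions

Define $\partial_i:A\to A$ by $(\partial_ia)(u)=a(uE_i)$. Then
$$\partial_i(ab)=\partial_i(a)\kappa_i(b)+a\,\partial_i(b),\qquad\kappa_i(b)=q^{(\alpha_i,|b|)}b.\tag{2}$$
Put $\varepsilon_i(a)=\max\{n:\partial_i^na\ne0\}$, with $\varepsilon_i(0)=-\infty$.

Suppose $\varepsilon_i(a)=m$ and $\varepsilon_i(b)=n$. The $q$-Leibniz rule gives $\partial_i^{m+n+1}(ab)=0$ and
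$$\partial_i^{m+n}(ab)=c\,\partial_i^m(a)\,\kappa_i^m(\partial_i^nb)\quad\text{with }c\in\mathbb A\setminus\{0\}.\tag{3}$$
Since $A$ is an Ore domain, $\varepsilon_i$ extends to its skew field of fractions and satisfies
$$\varepsilon_i(ab)=\varepsilon_i(a)+\varepsilon_i(b),\qquad\varepsilon_i(a+b)\le\max(\varepsilon_i(a),\varepsilon_i(b)).$$

For homogeneous $a\neq0$ in $A$, put $\tau_i(a)=\partial_i^{\varepsilon_i(a)}a$. By (3), $\tau_i$ is multiplicative up to nonzero scalars. The action of $E_i$ on extremal vectors gives
$$\varepsilon_i(D_\gamma)=\max(0,-\gamma(i)),\qquad \tau_i(D_\gamma)\in\mathbb K^\times D_{s_i\gamma}\ \text{ if }\gamma(i)\le0.\tag{4}$$

We write $X^m$, $m\in\mathbb Z^r$, for the normalised Laurent monomials of a quantum seed, and $\mathbf e_k$ for the standard basis of $\mathbb Z^r$.

**Proposition 3.1.** *For every $j\in I$ and every seed mutation equivalent to $\Sigma(\mathbf i)$,*
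$$\varepsilon_j\Big(\sum_mc_mX^m\Big)=\max\{\varepsilon_j(X^m):c_m\ne0\}.\tag{5}$$

*Proof.* First consider $\Sigma(\mathbf i)$. After multiplying by a monomial, we may assume that all exponents lie in $\mathbb N^r$.

If $\alpha_j$ is not one of the $\beta_k$, then $w_k^{-1}\alpha_j>0$ for all $k$. By (4), $\partial_j$ kills every $X_k$, and (5) follows.

Suppose $\alpha_j=\beta_p$. Then $w_k^{-1}\alpha_j$ is positive for $k<p$ and negative for $k\ge p$. Thus $\gamma_k(j)\ge0$ for $k<p$ and $\gamma_k(j)\le0$ for $k\ge p$. For $k\ge p$ we also have
$$s_jw_k=s_{i_1}\cdots\widehat{s_{i_p}}\cdots s_{i_k}.$$
Let $\mathbf i'$ be the reduced word of $s_jw$ obtained by deleting the $p$-th letter. By (4), up to nonzero scalars:

- the $\tau_j(X_k)$ with $k\ne p$ are exactly the variables of $\Sigma(\mathbf i')$;
- $\tau_j(X_p)=X_{p^-}=\tau_j(X_{p^-})$, where $X_0=1$.

So $\tau_j(X^m)$ is a nonzero multiple of a monomial of $\Sigma(\mathbf i')$. Its exponent is a linear function of $m$, with kernel $\mathbb Z(\mathbf e_p-\mathbf e_{p^-})$, where $\mathbf e_0=0$.

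Since $\gamma_p(j)=-1$, we have $\varepsilon_j(X_p)=1$, whereas $\varepsilon_j(X_{p^-})=0$. Hence distinct monomials with the same value of $\varepsilon_j$ have linearly independent images under $\tau_j$. If $n$ is the right side of (5), then
$$\partial_j^n\sum_mc_mX^m=\sum_{\varepsilon_j(X^m)=n}c_m\tau_j(X^m)\ne0 .$$
This proves (5) for $\Sigma(\mathbf i)$.

Now assume (5) for a seed $\Sigma$, and mutate at $k$. After multiplication by a power of the new variable $X_k'$, a Laurent polynomial in the new seed has the form
$$a=\sum_{n\ge0}C_n(X_k')^n,$$
where the $C_n$ are Laurent polynomials in the $X_l$, $l\neq k$. When $C_n(X_k')^n$ is expanded in $\Sigma$, every monomial has $X_k$-exponent $-n$. These expansions therefore have disjoint supports, and (5) for $\Sigma$ gives
$$\varepsilon_j(a)=\max_n\big(\varepsilon_j(C_n)+n\,\varepsilon_j(X_k')\big).$$
Applying (5) to each $C_n$ proves it for the new seed. ∎

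**Remark 3.2.** The same proof works at $q=1$. By (5), the values of $\varepsilon_j$ on quantum and on classical cluster variables satisfy the same recursion, with the same initial values (4). So specialising a cluster variable does not change $\varepsilon_j$.

For $H\subseteq I$, let $w_{0,H}$ be the longest element of the parabolic subgroup $W_H$. Put $w_J=w_{0,I\setminus J}\,w_0$. The roots $\beta_k$ for $w_J$ are the positive roots not supported on $I\setminus J$. Define
$$A_J=\{a\in A:\partial_ia=0\text{ for all }i\notin J\}.$$

**Lemma 3.3.** $A_J=A(w_J)$.

*Proof.* For $i\notin J$, the function $\varepsilon_i$ vanishes on the initial variables of $A(w_J)$. So $A(w_J)\subseteq A_J$ by (5).

The rank of $(A_J)_\beta$ is the generic rank of $(U^+/\sum_{i\notin J}U^+E_i)_\beta$. This is at most the corresponding dimension at $q=1$. By the classical PBW theorem, that dimension is the number of ways of writing $\beta$ as a sum of the $\beta_k$, which is the rank of $A(w_J)_\beta$. So the two ranks agree.

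Extending a reduced word of $w_J$ to one of $w_0$, we see from (F1) that $A(w_J)$ is an $\mathbb A$-module direct summand of $A$. Equality follows. ∎

## 4. Proof of Theorem A

### 4.1. A model for $R_J$

Let $F$ be the skew field of fractions of $A_J$. Form the skew Laurent ring $\bigoplus_{\lambda\in P_J}F\Delta^\lambda$, with
$$\Delta^\lambda\Delta^\mu=\Delta^{\lambda+\mu},\qquad\Delta^\lambda a=q^{-(\lambda,|a|)}a\Delta^\lambda$$
for homogeneous $a$.

The annihilator of $v_{-\lambda}$ in $\mathbb K\otimes U^+$ is the left ideal generated by the $E_i^{\lambda(i)+1}$. Restriction to $U^+$ therefore identifies $R_\lambda$ with
$$\{a\in A:\varepsilon_i(a)\le\lambda(i)\text{ for all }i\in I\}.$$
If elements of $R_\lambda$ and $R_\mu$ restrict to homogeneous $a$ and $b$, the coproduct formula shows that their product restricts to $q^{-(\lambda,|b|)}ab$. Thus, as algebras,
$$R_J=\bigoplus_{\lambda\in P_J}\{a\in A_J:\varepsilon_j(a)\le\lambda(j)\text{ for all }j\in J\}\,\Delta^\lambda,\tag{6}$$
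with $\Delta_j=\Delta^{\varpi_j}$. The summands with $\lambda$ not dominant are zero.

For homogeneous $a\neq0$ define
$$[a,\lambda]=q^{-(\lambda,|a|)/2}a\Delta^\lambda,\qquad d(a)=\sum_{j\in J}\varepsilon_j(a)\varpi_j,\qquad\widehat a=[a,d(a)].$$
Direct calculation gives
$$[a,\lambda][b,\mu]=q^{((\mu,|a|)-(\lambda,|b|))/2}\,[ab,\lambda+\mu].\tag{7}$$

### 4.2. Lifting seeds

Fix a reduced word $\mathbf i$ of $w_J$, and let $\Sigma$ be any seed mutation equivalent to $\Sigma(\mathbf i)$. Write $X^mX^n=q^{L(m,n)/2}X^{m+n}$, and let $b_k\in\mathbb Z^r$ be the columns of its exchange matrix. Compatibility means that $L(b_k,n)=\delta_kn_k$ for some $\delta_k>0$. The $Q$-grading gives $|X^{b_k}|=0$.

By (7), the elements $[X^m,\lambda]$ form the normalised basis of a quantum torus on the lattice $\mathbb Z^r\oplus P_J$, with skew form
$$\widehat L((m,\lambda),(n,\mu))=L(m,n)+(\mu,|X^m|)-(\lambda,|X^n|).$$
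Use the lattice basis consisting of the $(\mathbf e_k,d(X_k))$ and the $(0,\varpi_j)$. The corresponding variables are the $\widehat X_k$ and the $\Delta_j$. In this basis, $(m,\lambda)$ has coordinates
$$m_k\quad(1\le k\le r),\qquad\lambda(j)-\varepsilon_j(X^m)\quad(j\in J).\tag{8}$$

Declare the $\Delta_j$ frozen, and take the $k$-th exchange column to be $(b_k,0)$. By (8), this adds to the old matrix the rows
$$\widehat b_{jk}=-\varepsilon_j(X^{b_k}),\qquad j\in J.$$
These are the unique additional rows making all exchange relations $P_J$-homogeneous. Moreover,
$$\widehat L((b_k,0),(n,\mu))=L(b_k,n)=\delta_kn_k .$$
So we have defined a $P_J$-graded quantum seed $\widehat\Sigma$. Put $\widehat\Sigma_J=\widehat{\Sigma(\mathbf i)}$. It is given explicitly by (1) and (4).

**Lemma 4.1.** $\mu_k(\widehat\Sigma)=\widehat{\mu_k(\Sigma)}$.

*Proof.* Write $X_k'=X^{m^+}+X^{m^-}$, where $m^\pm=-\mathbf e_k+\max(\pm b_k,0)$. Put $c_j^\pm=\varepsilon_j(X^{m^\pm})$, so that $\widehat b_{jk}=c_j^--c_j^+$.

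The two exchange monomials in $\widehat\Sigma$ have $\Delta_j$-exponents $\max(c_j^\mp-c_j^\pm,0)$. By (8), they are $[X^{m^+},\lambda]$ and $[X^{m^-},\lambda]$, where $\lambda(j)=\max(c_j^+,c_j^-)$. Proposition 3.1 gives $\lambda=d(X_k')$, so their sum is $\widehat{X_k'}$.

The two seeds thus have the same variables, and hence the same commutation matrix. The first $r$ rows of their exchange matrices agree by the mutation rule. Mutation preserves homogeneity of exchange relations [GL, §3], and homogeneity determines the remaining rows. ∎

### 4.3. Conclusion of the proof

By (8) and Proposition 3.1,
$$\mathcal T(\widehat\Sigma)=\bigoplus_{\lambda\in P_J}\{a\in\mathcal T(\Sigma):\varepsilon_j(a)\le\lambda(j)\text{ for all }j\in J\}\,\Delta^\lambda .$$
By Lemma 4.1, the seeds $\widehat\Sigma$ form the mutation class of $\widehat\Sigma_J$. By (F1) and Lemma 3.3, $\bigcap_\Sigma\mathcal T(\Sigma)=A_J$. Intersecting over $\Sigma$ and using (6), we obtain $\mathcal U(\widehat\Sigma_J)=R_J$.

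A cluster monomial of $\widehat\Sigma$ has the form $[X^m,\lambda]\in R_\lambda$, where $X^m$ is a cluster monomial of $A_J$. The assertion about the dual canonical basis follows from (F3) and (F4). ∎

Lemma 4.1 also shows that **the cluster variables of $\mathcal A_J$ are the $\Delta_j$ and the lifts $\widehat x$ of the cluster variables $x$ of $A_J$.**

## 5. Good nodes

By (F2), the phrase "cluster variable of $A$" is unambiguous.

**Lemma 5.1.** *For any reduced word $\mathbf i$ of $w$, the cluster variables of $A(w)$ are exactly the cluster variables of $A$ that lie in $A(w)$.*

*Proof.* Extend $\mathbf i=(i_1,\dots,i_r)$ to a reduced word $\mathbf i_0$ of $w_0$. Let $\mathrm{ex}$ be the set of mutable indices of $\mathbf i$. By (1), the columns of $\Sigma(\mathbf i_0)$ indexed by $\mathrm{ex}$ are those of $\Sigma(\mathbf i)$, extended by zeros. This persists under mutations in $\mathrm{ex}$, so such mutations produce the same variables from both seeds. This proves one inclusion.

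Conversely, let $x\in A(w)$ be a cluster variable of $A$. Then $x\in\mathcal T(\Sigma(\mathbf i))$. Hence $x\neq X_l$ for $l>r$, and the expansion of $x$ in $\Sigma(\mathbf i_0)$ has no negative power of any $X_l$ with $l\notin\mathrm{ex}$. By (F5), some seed contains $x$ and all these $X_l$, and that seed is reached from $\Sigma(\mathbf i_0)$ by mutations in $\mathrm{ex}$. So $x$ is a cluster variable of $A(w)$. ∎

For $H\subseteq I$ and dominant $\lambda$, put
$$A^H=\bigoplus_{\beta\in Q_H^+}A_\beta,\qquad M^H(\lambda)=\{a\in A^H:\varepsilon_i(a)\le\lambda(i)\text{ for all }i\in H\}.$$
These are the analogues of $A$ and $R_\lambda$ for the subdiagram $H$. The operators $\partial_i$ with $i\notin H$ vanish on $A^H$. The module $M^H(\varpi_j)$ depends only on the component of $H$ containing $j$. By (F4), the weight spaces of $M^H(\lambda)$ are free, and
$$M^H(\lambda)M^H(\mu)=M^H(\lambda+\mu).\tag{9}$$

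**Proposition 5.2.** *If $j$ is a good node of a connected subdiagram $H$, then $M^H(\varpi_j)$ is spanned over $\mathbb A$ by $1$ and cluster variables of $A$.*

*Proof.* For a good node, all weights of the fundamental module have multiplicity one. If a cluster variable $x$ lies in a weight space of $M^H(\varpi_j)$, it spans that space over $\mathbb A$. Indeed, any other element is $cx$ with $c\in\mathbb K$, and expansion in a cluster containing $x$ shows that $c\in\mathbb A$. So it suffices to find a cluster variable in each weight space other than $\mathbb A\cdot1$. By Lemma 5.1, we may take it from any $A(w)$.

*Extremal weights.* Define $j^*\in H$ by $w_{0,H}\alpha_{j^*}=-\alpha_j$. The extremal weight spaces contain the minors
$$D_{u\varpi_{j^*},\,w_{0,H}\varpi_{j^*}},\qquad u\in W_H.$$
Extend a reduced word of $u$ to one of $w_{0,H}$. If $j^*$ does not occur after position $\ell(u)$, the minor is $1$. Otherwise apply the last assertion of (F1) to the first and last such occurrences. This settles the minuscule case.

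*The case $(B_n,1)$.* The only remaining weight is $\beta=\alpha_1+\dots+\alpha_n$. Take $\gamma=s_1\cdots s_n\varpi_n=\varpi_n-\beta$. Then $\gamma(1)=-1$, and $\gamma(i)\ge0$ for $i\neq1$. By (4), $D_\gamma\in M^H(\varpi_1)_\beta$. Up to a power of $q^{1/2}$, it is the last variable of $\Sigma(1,\dots,n)$.

*The case $(C_3,3)$.* Use coordinates with $\alpha_1=(1,-1,0)$, $\alpha_2=(0,1,-1)$ and $\alpha_3=(0,0,2)$. The six remaining weights are the permutations of $(1,1,0)$ and $(2,1,1)$.

For the reduced word $(3,2,3,1,2,3)$, the variables $X_1,\dots,X_6$ have weights
$$(0,0,2),\ (0,1,1),\ (0,2,2),\ (1,0,1),\ (1,2,1),\ (2,2,2).$$
By (4), each has $(\varepsilon_1,\varepsilon_2,\varepsilon_3)=(0,0,1)$. The exchange columns (1) are
$$b_1=(0,2,-1,0,0,0),\quad b_2=(-1,0,1,1,-1,0),\quad b_3=(1,-2,0,0,2,-1).$$
Suppressing powers of $q^{1/2}$, mutation at $1,2$ gives
$$X_1Y_1=X_2^2+X_3,\qquad X_2Y_2=Y_1X_4+X_5 .$$
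Mutation of the initial seed at $2,3,2$ gives
$$X_2Z_1=X_3X_4+X_1X_5,\qquad X_3Z_2=Z_1^2+X_1X_6,\qquad Z_1Z_3=Z_2X_5+X_4X_6 .$$
By (5), all five new variables again have $(\varepsilon_1,\varepsilon_2,\varepsilon_3)=(0,0,1)$. The weights of $Y_2,Z_1,Z_3$ are $(1,1,0)$, $(1,1,2)$, $(2,1,1)$. Together with $X_2,X_4,X_5$, they cover the six weights. ∎

## 6. Bad nodes

**Proposition 6.1.** *If $j$ is a bad node of a connected subdiagram $H$, there is $\beta\ne0$ such that the number of cluster variables of $A$ in $M^H(\varpi_j)_\beta$ is smaller than the rank of that module.*

The proof occupies this section.

### 6.1. Reduction to two cases

If $j\in H'\subseteq H$ and $\beta\in Q_{H'}^+$, then $M^{H'}(\varpi_j)_\beta=M^H(\varpi_j)_\beta$. So we may shrink $H$.

Suppose $j$ is not an end node. Since $H$ is not of type $A$, the node $j$ is node $2$ of a subdiagram of type $B_m$ or $C_m$ with $m\ge3$, or of type $D_m$ with $m\ge4$.

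The bad end nodes reduce to
$$(C_4,4),\ (E_6,2),\ (E_7,1),\ (E_8,8),\ (F_4,1),\ (F_4,4),\ (G_2,1),\ (G_2,2).$$

Let $\theta$ be the $j$-th fundamental weight of the root system of $H$. By these lists, we may assume one of the following:

- **(a)** $\theta$ is a root, and is $W_H$-conjugate to $\alpha_j$;
- **(b)** $(H,j)=(C_4,4)$.

In both cases we take $\beta=\theta$.

### 6.2. Atomic functions

Call $f\in\mathbb R[N]\setminus\{0\}$ **atomic** if it is nonnegative on $N_{\ge0}$ and has the following property. Whenever $h\in\mathbb R[N]$ satisfies $|h|\le Cf^p$ on $N_{\ge0}$, for some $C>0$ and integer $p\ge1$, we have $h\in\mathbb Rf^p$.

**Lemma 6.2.** *Classical cluster variables are atomic, and distinct ones are not proportional.*

*Proof.* Mutations and their inverses are subtraction-free. By (F6), every cluster therefore gives a bijection $N_{>0}\to\mathbb R_{>0}^{\ell(w_0)}$. In particular, a cluster variable $x$ is positive on $N_{>0}$ and nonnegative on $N_{\ge0}$.

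If $|h|\le Cx^p$, expand $h/x^p$ in a cluster containing $x$. This is a Laurent polynomial bounded on the positive orthant, so it is constant. Indeed, a nonzero exponent $m$ of maximal Euclidean length would make it unbounded along the curve $s\mapsto(e^{sm_k})_k$.

If $x=cy$ for cluster variables $x$ and $y$, the Laurent phenomenon over $\mathbb Z$ gives $c,c^{-1}\in\mathbb Z$. Positivity then gives $c=1$. ∎

Let $N_H\subseteq N$ be the unipotent group of $H$. Functions with weights in $Q_H^+$ are pulled back along the retraction $N\to N_H$, which maps $N_{\ge0}$ onto $(N_H)_{\ge0}$. An atomic function of such a weight is therefore atomic on $N_H$. For the rest of this section, all groups and roots are those of $H$.

Let $V$ be the real simple module of lowest weight $-\theta$, with zero weight space $V^0$, and put
$$Y=\{n\mapsto\xi(nv_{-\theta}):\xi\in(V^0)^*\}.$$
Then $\dim Y$ is the rank of $M^H(\varpi_j)_\theta$. By §2.2 and Lemma 6.2, the quantum cluster variables in that module specialise to pairwise non-proportional atomic elements of $Y$. So it suffices to prove the following.

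> The atomic elements of $Y$ lie on fewer than $\dim Y$ lines.

### 6.3. Case (a)

Here $\theta$ is the highest root or the highest short root. Let $H_\theta$ be the set of $i$ such that $\alpha_i$ is a weight of $V$; it contains $j$.

The module $V$ has a basis in which every $e_i$ has nonnegative entries. It consists of one vector $v_\alpha$ for each nonzero weight $\alpha$, and the vectors $u_i=e_iv_{-\alpha_i}$ for $i\in H_\theta$. See the explicit formulas in [Ja, Chapter 5A] at $q=1$, and [Ge].

Let $f_i(n)$ be the $u_i$-coordinate of $nv_{-\theta}$. The $f_i$ form a basis of $Y$. On any product of elements $n_{i_k}(t_k)$, they are polynomials in the $t_k$ with nonnegative coefficients.

**Step 1: every atomic $f=\sum c_if_i$ is a multiple of one $f_i$.** Fix $i\in H_\theta$. By Zariski density, there is $n\in N_{\ge0}$ such that the $v_{-\alpha_i}$-coordinate $c$ of $nv_{-\theta}$ is positive. Then
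$$f(n_i(t)n)=f(n)+c\,c_i\,t .$$
Letting $t\to\infty$ gives $c_i\ge0$. Consequently $0\le c_if_i\le f$ on $N_{\geq0}$ for every $i$, and atomicity proves the claim.

It remains to show that $f_j$ is not atomic.

**Step 2: a symmetry of $f_j$.** Let $\iota$ be the anti-automorphism of $N$ fixing every $n_i(t)$. Regard functions on $N$ as functionals on $U(\mathfrak n)$. Then $Y$ consists of the functionals of weight $\theta$ that vanish on
$$U(\mathfrak n)e_j^2\quad\text{and}\quad U(\mathfrak n)e_i\quad(i\ne j).$$
The functional $f_j$ also vanishes on
$$e_j^2U(\mathfrak n)\quad\text{and}\quad e_iU(\mathfrak n)\quad(i\ne j).$$
These conditions determine $f_j$ up to a scalar, because for $i\in H_\theta$ the only basis element not vanishing on $e_iU(\mathfrak n)$ is $f_i$. The map $\iota$ interchanges the two sets of conditions, so $f_j\circ\iota=\pm f_j$. Positivity forces $f_j\circ\iota=f_j$.

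**Step 3: a palindromic word.** The shortest element of $W$ taking a dominant weight to a conjugate $\mu$ has length $\#\{\alpha>0:\langle\alpha^\vee,\mu\rangle<0\}$. Let $y=s_{i_p}\cdots s_{i_1}$ be the shortest element with $y\theta=\alpha_j$. Then $p\ge1$, since $\theta(j)=1$ while $\alpha_j(j)=2$.

The reflection $s_j$ permutes the positive roots other than $\alpha_j$. So exactly $2p+1$ positive roots are not orthogonal to $\alpha_j$. By conjugacy, the same holds for $\theta$. Hence $y^{-1}s_jy$ is the shortest element taking $-\theta$ to $\theta$, and it has the reduced word
$$(i_1,\dots,i_r)=(i_1,\dots,i_p,j,i_p,\dots,i_1),\qquad r=2p+1.$$
In particular $w_0=(y^{-1}s_jy)\,w_{0,H\setminus\{j\}}$, with lengths adding.

Put $n(t)=n_{i_r}(t_r)\cdots n_{i_1}(t_1)$. By (F6), every element of $N_{>0}$ has the form $n(t)n'$, with all $t_k>0$ and $n'v_{-\theta}=v_{-\theta}$.

Define $\mu_0=-\theta$ and $\mu_k=s_{i_k}\mu_{k-1}=\mu_{k-1}+\nu_k\alpha_{i_k}$. Then
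$$\nu_k>0,\qquad\mu_p=-\alpha_j,\qquad\nu_{p+1}=2,\qquad\nu_{r+1-k}=\nu_k.$$

**Step 4: the inequality.** Let $h(n)$ be the $v_\theta$-coordinate of $nv_{-\theta}$. We claim that
$$h(n(t))=c\prod_kt_k^{\nu_k}\quad\text{with }c>0.$$
After $k-1$ factors have been applied, the vector lies in the Demazure module $U(\mathfrak b^-)v_{\mu_{k-1}}$, all of whose weights are at most $\mu_{k-1}$. The only such weight on the $\alpha_{i_k}$-string through $\mu_k$ is $\mu_{k-1}$. The claim follows by induction on $k$.

The monomial $m=t_1^{\nu_1}\cdots t_p^{\nu_p}\,t_{p+1}$ occurs in $f_j(n(t))$ with positive coefficient, because $e_je_{i_p}^{\nu_p}\cdots e_{i_1}^{\nu_1}v_{-\theta}$ is a positive multiple of $u_j$. Since the word is palindromic, Step 2 shows that
$$m'=t_{p+1}\,t_{p+2}^{\nu_{p+2}}\cdots t_r^{\nu_r}$$
occurs as well. All coefficients are nonnegative, and $mm'=\prod_kt_k^{\nu_k}$. Hence
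$$0\le h\le Cf_j^2$$
on $N_{>0}$, and so on $N_{\ge0}$.

But $h(n(t))$ is a nonzero monomial, whereas $f_j(n(t))$ contains the distinct monomials $m$ and $m'$. So $h\notin\mathbb Rf_j^2$, and $f_j$ is not atomic. This settles case (a).

### 6.4. Case (b)

Realise $N\subset Sp_8$ using matrix units, by
$$n_i(t)=(1+tE_{i,i+1})(1+tE_{8-i,9-i})\quad(i\le3),\qquad n_4(t)=1+tE_{45}.$$
All minors of elements of $N_{\ge0}$ are nonnegative.

For $S,T\subseteq\{1,2,3,4\}$ of equal size, let $[S|T]$ be the minor with columns $\{5,6,7,8\}$ and rows $S\cup\{9-b:1\le b\le 4,\ b\notin T\}$. These are the Plücker coordinates on the big cell of the Lagrangian Grassmannian. In the usual coordinates on that cell, $\sigma_{ab}=[a|b]$ is a generic symmetric $4\times4$ matrix, and $[S|T]$ is its minor with rows $S$ and columns $T$. For $i\le3$, left multiplication by $n_i(t)$ adds $t$ times row $i+1$ of $\sigma$ to row $i$, and does the same for columns.

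The space $Y$ has the basis
$$f=[12|34],\qquad g=[14|23],$$
and $[13|24]=f+g$.

Left multiplication by $n_2(t)$ fixes $g$ and adds $t[13|34]$ to $f$. Left multiplication by $n_1(t)$ fixes $f$ and adds $t[24|23]$ to $g$. As in Step 1 above, an atomic element of $Y$ has nonnegative coefficients in this basis, and so is a multiple of $f$ or of $g$. We show that $g$ is not atomic.

Put $h=\sigma_{14}[123|234]$. Sylvester's identity gives
$$h=[12|24]\,[13|34]-f(f+g).$$
For $a,b,c,d\ge0$ we have $(a-b)(c-d)\le(\sqrt{ac}-\sqrt{bd})^2$. On $N_{\ge0}$ it follows that
$$
\begin{aligned}
[12|24]\,[13|34]&=(\sigma_{12}\sigma_{24}-\sigma_{14}\sigma_{22})(\sigma_{13}\sigma_{34}-\sigma_{14}\sigma_{33})\\
&\le\big(\sqrt{\sigma_{12}\sigma_{34}\sigma_{13}\sigma_{24}}-\sigma_{14}\sqrt{\sigma_{22}\sigma_{33}}\big)^2 .
\end{aligned}
$$
The expression being squared is nonnegative, since both minors are. By the arithmetic–geometric mean inequality and $[23|23]\ge0$, it is at most
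$$\tfrac12(\sigma_{12}\sigma_{34}+\sigma_{13}\sigma_{24})-\sigma_{14}\sigma_{23}=f+\tfrac12g .$$
Therefore
$$0\le h\le(f+\tfrac12g)^2-f(f+g)=\tfrac14g^2 .$$
The nonzero polynomial $h$ is divisible by $\sigma_{14}$, whereas $g=\sigma_{12}\sigma_{34}-\sigma_{13}\sigma_{24}$ is not. So $g$ is not atomic. This completes the proof of Proposition 6.1. ∎

## 7. Proofs of Theorem B and Corollary C

Put $I'=I\setminus J_0$ and $J'=J\setminus J_0$. Let $\mathcal A'\subseteq R'$ be the two localisations in Theorem B. By (6),
$$R'=\bigoplus_{\lambda\in P_{J'}^+,\ \mu\in P_{J_0}}\{a\in A:\varepsilon_i(a)\le\lambda(i)\text{ for all }i\in I'\}\,\Delta^{\lambda+\mu}.\tag{10}$$
A nonzero element of $A$ of nonzero weight is not killed by all the $\partial_i$. So $d(x)\ne0$ for every cluster variable $x$ of $A_J$.

### Sufficiency

Assume that every $j\in J'$ is good in its component of $I'$.

By Lemmas 3.3 and 5.1, every cluster variable $x$ of $A_{J_0}$ is a cluster variable of $A_J$. Since $d(x)\in P_{J_0}$, we get $x\doteq\widehat x\,\Delta^{-d(x)}\in\mathcal A'$. By (F1),
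$$A_{J_0}\subseteq\mathcal A'.\tag{11}$$

Let $j\in J'$. A cluster variable $x$ of $A$ lying in $M^{I'}(\varpi_j)$ belongs to $A_J$ and has $d(x)=\varpi_j$. By Lemma 5.1, $x\Delta_j\doteq\widehat x\in\mathcal A_J$. Proposition 5.2 and (9) now give
$$M^{I'}(\lambda)\Delta^\lambda\subseteq\mathcal A_J\qquad\text{for all }\lambda\in P_{J'}^+.\tag{12}$$

Extend a reduced word of $w_{J_0}$ to one of $w_0$. The additional roots $\beta_k$ are exactly the positive roots supported on $I'$. By weights, the ordered monomials in the corresponding $z_k$ form a basis of $A^{I'}$. So multiplication is an $\mathbb A$-module isomorphism
$$A_{J_0}\otimes_{\mathbb A}A^{I'}\longrightarrow A .$$
For $i\in I'$, formula (2) shows that $\partial_i$ corresponds to $1\otimes\partial_i$. Since $A_{J_0}$ is free over $\mathbb A$,
$$\{a\in A:\varepsilon_i(a)\le\lambda(i)\text{ for all }i\in I'\}=A_{J_0}\,M^{I'}(\lambda).$$
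Together with (10), (11) and (12), this proves $R'=\mathcal A'$.

### Necessity

Suppose $j\in J'$ is bad in its component $H$ of $I'$. Choose $\beta\in Q_H^+$ as in Proposition 6.1. Both algebras are graded by $Q\times P_J$. By (10), the component of $R'$ of bidegree $(\beta,\varpi_j)$ is the free module $M^H(\varpi_j)_\beta\,\Delta_j$. Let $\rho$ be its rank.

Consider a product of generators of $\mathcal A'$ with this bidegree. Each factor $\widehat x$ has weight in $Q_H^+$, so its degree $d(x)$ is a nonzero element of $P_{J'}^+$. The factors $\Delta_i$ with $i\in J'$ also have nonzero degree in $P_{J'}^+$. The remaining factors are the $\Delta_i^{\pm1}$ with $i\in J_0$.

Since the total degree is $\varpi_j$, the factors of the last kind cancel, and exactly one other factor occurs. As $\beta\neq0$, the product is $\doteq\widehat x$ for a single cluster variable $x\in M^H(\varpi_j)_\beta$.

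By Lemma 5.1 and Proposition 6.1, this component of $\mathcal A'$ is spanned by fewer than $\rho$ elements. Their images cannot span a free module of rank $\rho$ over any nonzero commutative ring. This proves Theorem B. ∎

### Proof of Corollary C

(1) The equivalence is Theorem B with $J_0=\varnothing$. By Theorem A, each cluster variable can be rescaled to a dual canonical basis element, which lies in the $\mathbb Z[q^{\pm1}]$-form. If all nodes of $J$ are good, Proposition 5.2 and Lemma 5.1 show that the rescaled variables include the whole dual canonical basis of each $R_{\varpi_j}$, $j\in J$. These elements generate the form by (F4).

(2) Let $J_0$ be the set of non-minuscule nodes of $J$. A minuscule node remains minuscule in every connected subdiagram containing it. So Theorem B gives equality of the localisations over $\mathbb A$.

Now specialise to $\mathbb C$ at $q^{1/2}=1$. By Remark 3.2, each $\widehat x$ becomes the homogeneous lift of minimal degree of the corresponding classical cluster variable. These lifts and the $\Delta_j$ generate the algebra of [GLS08, §10]. That paper uses cosets on the opposite side and initial minors $D_{u\varpi_i,w_0\varpi_i}$; the anti-automorphism $\iota$ carries these to our minors $D_{-u\varpi_i}$. The specialised equality is therefore their conjecture. ∎
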